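# Howe's correspondence and wave front sets over a p-adic field, a converse theorem

Claude

*Autonomous unpublished manuscript*

The moment maps of a dual pair add a column to the Young diagram of a nilpotent orbit. Howe's correspondence is known to act in a similar way on the leading terms of characters.

We prove a converse over a p-adic field. Suppose that a leading nilpotent element in the character of an irreducible representation of a classical group has a hyperbolic plane in its kernel. Then, with one necessary exception and up to a twist, the representation comes from a unique irreducible representation of a smaller group. Neither unitarity nor the stable range is assumed.

**Contents**

1. Introduction
2. Dual pairs and nilpotent orbits
3. The constituents of the Weil representation
4. Eigenvectors in the Whittaker coinvariants
5. The representation $\eta(\Pi')$
6. The converse theorem and its consequences

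Appendix A. The coinvariants of an induced representation

## 1. Introduction

For a real dual pair in the stable range, the character and the wave front set of the lift of a unitary representation are known, see [Prz18] and [LM15]. Over a p-adic field, Loke and Przebinda [LP23] defined an integral kernel and conjectured that it transfers characters to maximal Howe quotients. They showed that its lowest term is governed by the moment maps, and they studied the stable range in [LP22]. The lifting of wave front sets was studied by Mœglin [Mœ98], and that of generalized Whittaker models by Gomez and Zhu, [GZ14], [Zhu19].

These results start with a representation of the smaller group. One would also like to recognize from the character of a representation that it comes from a smaller group. Howe [How82] and Li [Li89] proved a result of this kind: unitary representations of low rank are lifts in the stable range. Our aim is a criterion for all irreducible admissible representations, reaching far beyond that range.

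Let $G$ be a symplectic, metaplectic, orthogonal or unitary group of a space $V$, and let $\mathcal O$ be the orbit of a nilpotent element $y$. Let $\operatorname{Irr}_{\mathcal O}(G)$ be the set of irreducible representations in whose wave front set $\mathcal O$ is maximal. The space $V'=V/\ker y$ forms a dual pair with $V$. It carries the orbit $\mathcal O'$ obtained by erasing the first column of $\mathcal O$. We impose the following condition.

**(H)** *The non-degenerate part of $\ker y$ is isotropic and is not a two-dimensional quadratic space.*

For a symplectic space, (H) says only that $1$ is a part of the partition of $\mathcal O$. For a unitary or orthogonal group it holds as soon as $1$ occurs at least three or five times, respectively.

Under (H), Theorem 14 gives a bijection
$$
\{\text{characters of }G(V)\}\times \operatorname{Irr}_{\mathcal O'}(G')\longrightarrow \operatorname{Irr}_{\mathcal O}(G),\qquad (\nu,\Pi')\mapsto \nu\otimes\eta(\Pi'),
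$$
which preserves the leading coefficients of the characters. Here $\eta(\Pi')$ is the unique constituent of rank $\dim V'$ in a maximal Howe quotient. Its uniqueness, and the injectivity of $\eta$, are proved for dual pairs of all sizes in Theorem 12. It need not be the irreducible quotient. As consequences we extend Li's classification to non-unitary representations, and we list all the representations attached to a large family of orbits.

The proof uses the split torus of a hyperbolic plane in $\ker y$. In section 4 we show that one eigenvector of this torus in the Whittaker coinvariants forces a specific character to occur in every cuspidal datum into which the representation embeds. The main device is to lengthen all the Jordan blocks of $y$ by parabolic induction, which removes the troublesome Bruhat cells. In section 3 we show that a representation with this property is a constituent of the Weil representation.

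We do not treat quaternionic pairs, the unitarity of $\eta(\Pi')$, or the conjecture of [LP23] itself.

## 2. Dual pairs and nilpotent orbits.

### 2.1. Notation.

Let $\mathbb F$ be a non-archimedean local field of characteristic $0$, with a prime element $\varpi$ and a non-trivial additive character $\psi$. The residual characteristic is arbitrary. Let $\mathbb D$ be $\mathbb F$ or a quadratic extension of it, with module $|\cdot|$. Dimensions are taken over $\mathbb D$.

A *space* is a $\mathbb D$-vector space $V$ with a non-degenerate hermitian or skew-hermitian form. Its full isometry group is $G(V)$, with the Lie algebra $\mathfrak g=\mathfrak g(V)$. Set $\epsilon=1$ if $V$ is symplectic, $\epsilon=-1$ if $V$ is quadratic, and $\epsilon=0$ if $\mathbb D\ne\mathbb F$. A hyperbolic plane is denoted by $H$.

Let $V,V'$ be spaces of opposite types and let $r=\dim V'$. Put $G=G(V)$, except that $G$ is the metaplectic cover when $V$ is symplectic and $r$ is odd. Define $G'$ in the same way. Representations are smooth, and those of metaplectic groups are genuine. A *constituent* is an irreducible subquotient.

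The Weil representation $\omega=\omega_{V,V'}$ of $G\times G'$ is normalized as in [GI14], by two characters of $\mathbb D^\times$ which stay fixed along Witt towers. The one attached to $V'$ is called $\chi$. It is the discriminant character if $V'$ is quadratic, and it is trivial if $V'$ is symplectic. If $\mathbb D\neq\mathbb F$, it restricts on $\mathbb F^\times$ to the $r$-th power of the norm residue character. Set
$$
\chi_z=\chi|\cdot|^z,\qquad l=\dim V-r+\epsilon,\qquad s=\frac{1-l}{2}.
$$
We call $l$ the *level* of the pair. For an irreducible representation $\Pi'$ of $G'$ let
$$
\Omega(\Pi')=(\omega\otimes\Pi')_{G'}.
$$
This is the maximal Howe quotient attached to the contragredient of $\Pi'$. It has finite length, [Kud86], [MVW87].

### 2.2. The moment maps.

Let $W=\operatorname{Hom}(V',V)$, $\tau(w)=ww^*\in\mathfrak g$ and $\tau'(w)=w^*w\in\mathfrak g'$. Let $W^\circ\subseteq W$ be the set of injective maps.

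If $w\in W^\circ$ and $y=\tau(w)$, then $w^*$ identifies $V'$ with $V/\ker y$, carrying the form $(yu,v)$ up to a fixed sign. Conversely, every $y\in\mathfrak g$ lies in $\tau(W^\circ)$ for exactly one isometry class of spaces $V'$.

If $y$ is nilpotent, we choose an $\mathfrak{sl}_2$-triple with $y$ in degree $-2$. This gives gradings $V=\bigoplus V_i$ and $\mathfrak g=\bigoplus\mathfrak g_i$. Let $M_j$ be the multiplicity space of the Jordan blocks of size $j$. Then $\ker y$ is the direct sum of its radical and $M_1$, so (H) is a condition on $M_1$.

**Lemma 1.**

(i) *The moment maps on $W^\circ$ give a bijection $\mathcal O\leftrightarrow\mathcal O'$ between the orbits in $\tau(W^\circ)$ and those in $\tau'(W^\circ)$. It preserves nilpotency and the closure relations. The set $\tau'(W^\circ)$ is open in $\mathfrak g'$, and $\tau(W^\circ)$ is open among the elements of rank at most $r$.*

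(ii) *If the Witt index of $V$ is at least $r$, then $W^\circ$ is dense in every fiber of $\tau'$.*

(iii) *If $y$ is nilpotent of rank $r$, then the Witt index of $V$ exceeds that of $M_1$ by at most $r$.*

*Proof.* (i) On $W^\circ$ the fibers of $\tau'$ are $G$-orbits by Witt's theorem, and the fibers of $\tau$ are $G'$-orbits. The map $\tau'$ is a submersion there. The map $\tau$ is open into the elements of rank at most $r$, because nearby non-degenerate forms are isometric by maps near the identity. Thus both orbit spaces are homeomorphic to $G\backslash W^\circ/G'$. Finally, $ww^*$ is nilpotent exactly when $w^*w$ is.

(ii) Every form on $V'$ is pulled back from $H^r$ by an injective map. So, given $w$, there is $w_1\in W^\circ$ with $\tau'(w_1)=\tau'(w)$. By Witt's theorem we may assume $w_1=w$ on a complement to $\ker w$. Multiply $w_1$ on $\ker w$ by a scalar tending to $0$.

(iii) If there are $b$ blocks of size at least $2$, their sum is the sum of $H^b$ and a space of dimension $r-b$. ∎

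We call $\mathcal O'$ the *descent* of $\mathcal O$, and $\mathcal O$ the *lift* of $\mathcal O'$.

### 2.3. The wave front set.

Let $B$ be the multiple of the trace form used in [GZ14]. For a nilpotent $y$ put
$$
U=\exp\mathfrak g_{\ge1},\qquad N=\exp\mathfrak g_{\ge2},\qquad \psi_y(\exp Z)=\psi(B(y,Z)).
$$
Let $\mathcal S_y$ be the irreducible representation of $U$ on which $N$ acts by $\psi_y$. For any representation $Y$ of $G$ the twisted coinvariants factor as
$$
Y_{N,\psi_y}=\operatorname{Wh}_y(Y)\otimes\mathcal S_y .
$$
The functor $\operatorname{Wh}_y$ is exact. A cover of $G(M_1)$ acts on $\mathcal S_y$ by the Weil representation, and hence acts on $\operatorname{Wh}_y(Y)$.

If $Y$ has finite length, its character near the identity is $\sum_{\mathcal O}c_{\mathcal O}(Y)\hat\mu_{\mathcal O}$, with the normalizations of [MW87]. The wave front set $\operatorname{WF}(Y)$ is the closure of the union of the orbits with $c_{\mathcal O}(Y)\neq0$. Its maximal orbits will be called *leading*. We shall use the following two known theorems.

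**Theorem 2** ([MW87], [Var14], [Pat15]). *The leading orbits of $Y$ are the maximal ones among the orbits with $\operatorname{Wh}_y(Y)\ne0$. For a leading orbit, $c_{\mathcal O}(Y)=\dim \operatorname{Wh}_y(Y)$.*

**Theorem 3** ([GZ14], [Zhu19, Theorem 3.7 and Proposition 3.8]). *Let $y\in\mathfrak g$ be nilpotent.*

(a) *If $\operatorname{Wh}_y(\Omega(\Pi'))\ne0$, then $y=\tau(w)$ for some $w\in W$ with $\operatorname{Wh}_{\tau'(w)}(\Pi')\neq0$.*

(b) *Let $y=\tau(w)$ and $y'=\tau'(w)$, with $w\in W^\circ$. Then $\operatorname{Wh}_y(\omega)\cong\operatorname{ind}_{U'}^{G'}\mathcal S_{y'}^\vee$, and the cover of $G(M_1)$ acts on this space by a character. In particular $\operatorname{Wh}_y(\Omega(\Pi'))\cong\operatorname{Wh}_{y'}(\Pi')$.*

## 3. The constituents of the Weil representation.

### 3.1. Words.

We write $\times$ and $\rtimes$ for normalized parabolic induction. In the metaplectic case, genuine representations of the covers of general linear groups are identified with ordinary ones by means of the Weil index, as usual. Let $Z[a,b]$ be the one-dimensional submodule of $\chi_a\times\chi_{a+1}\times\dots\times\chi_b$.

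When $V=V^\flat\oplus H$, we write $H=\ell\oplus\ell^*$ with isotropic lines $\ell,\ell^*$. Let $P$ be the stabilizer of $\ell$, with the Levi factor $A\times G^\flat$, where $A=\operatorname{GL}(\ell)=\mathbb D^\times$. Its normalized Jacquet functor is denoted by $J$.

A *word* is a sequence $\mathbf w=(\rho_1,\dots,\rho_n;\sigma)$ of irreducible cuspidal representations of the factors of a Levi subgroup. The $\rho_i$ are its *letters*. Here cuspidality refers to the stabilizers of all isotropic subspaces, so that $\mathrm O(H)$ has no cuspidal representation. Put $I(\mathbf w)=\rho_1\times\dots\times\rho_n\rtimes\sigma$.

The words of a representation are those which occur in its Jacquet modules. For an irreducible $\Pi$, they are the $\mathbf w$ with $\Pi\hookrightarrow I(\mathbf w)$. We say that $\Pi$ is *forced* if $\chi_s$ is a letter of every one of its words.

### 3.2. The classes $\mathcal Z_l$.

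Fix $\chi$, the parity of $\dim V'$, and the Witt tower of $V$. In this subsection, when $V$ is quadratic, $\omega\otimes\det$ also counts as a Weil representation. Let $\mathcal Z_l$ be the class of the constituents of the finite length $G$-quotients of the Weil representations of level $l$.

We recall four facts. The first two are cases of Kudla's filtration, [Kud86], [MVW87, Chapter 3].

**(K1)** There is a surjection $J\omega_{V^\flat\oplus H,V'}\to\chi_s\otimes\omega_{V^\flat,V'}$. Its kernel is zero if $V'$ is anisotropic. If $V'=V'^\flat\oplus H$, the kernel is parabolically induced to $G'$ from $C_c^\infty(\mathbb D^\times)\otimes\omega_{V^\flat,V'^\flat}$.

**(K2)** Take the Jacquet module of $\omega_{V\oplus H^m,V'\oplus H^m}$ along the stabilizer of an $m$-dimensional isotropic subspace of the second space. It contains $C_c^\infty(\operatorname{GL}_m)\rtimes\omega_{V,V'}$. On the quotient, $\operatorname{GL}_m$ acts by a character if $m=1$, and without cuspidal constituents if $m\geq 2$.

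**(D)** Let $\mathbb V=H^n$, where $n+\epsilon$ has the fixed parity. Then the unitary degenerate principal series induced from $\chi\circ\det_n$ is a sum of quotients of the Weil representations $\omega_{\mathbb V,V'}$ with $\dim V'=n+\epsilon$. See [KR92], [KS97] and [GI14, §7].

**(R)** Let $\sigma$ be cuspidal, and let $l_0$ be the largest level at which it is a quotient of a Weil representation. If $z$ is real and $\chi_z\rtimes\sigma$ is reducible, then $|z|=(l_0+1)/2$.

In (R), reducibility at this point follows from Kudla's theorem on cuspidal lifts [Kud86] and the conservation relation [SZ15]. The uniqueness of $|z|$ is Silberger's theorem [Sil80], applied to the identity component in the orthogonal case. For metaplectic groups see [HM11].

**Lemma 4.** *A constituent of a finite length $G$-quotient of $\omega$ is a constituent of $\Omega(\Pi')$ for some irreducible $\Pi'$.*

*Proof.* The quotient factors through $\omega/\mathfrak m\omega$, for an ideal $\mathfrak m$ of finite codimension in the Bernstein center of $G$. The representations killed by $\mathfrak m$ are equivalent to the modules over a finite-dimensional algebra. Filter $\omega/\mathfrak m\omega$ by the powers of the radical of this algebra. Each layer is a quotient of finitely many copies of the top layer, which is a finite sum of maximal isotypic quotients of $\omega$.

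Hence $\omega/\mathfrak m\omega$ has finite length under $G\times G'$. So it is a quotient of $\omega/\mathfrak m'\omega$ for a similar ideal $\mathfrak m'$ attached to $G'$. The radical filtration of this last module shows that each of its $G$-constituents occurs in some $\Omega(\Pi')$. ∎

**Lemma 5.**

(a) $\mathcal Z_{l+2}\subseteq\mathcal Z_l$.

(b) *If $\Pi\in\mathcal Z_l$ and $\rho$ is an irreducible representation of $\operatorname{GL}_m$, then all the constituents of $\rho\rtimes\Pi$ lie in $\mathcal Z_l$.*

(c) *If $l\geq1$ and $\sigma$ is cuspidal, then all the constituents of $Z[s,-s]\rtimes\sigma$ lie in $\mathcal Z_l$.*

(d) *Let $s<0$ and $\Pi\in\mathcal Z_{l-2}$, and suppose that neither $\chi_s$ nor $\chi_{-s}$ is a letter of $\Pi$. Then $\chi_s\rtimes\Pi$ has a unique irreducible submodule, and it lies in $\mathcal Z_l$.*

*Proof.* Part (a) is (K1) with the two spaces exchanged. In (b) and (d), let $Y$ be a finite length quotient of a Weil representation of the given level, with $\Pi$ as a constituent.

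(b) We may assume that $\rho$ is cuspidal. If $m\ge2$, the $\operatorname{GL}_m$-cuspidal part of the Jacquet module in (K2) is a direct summand, and it maps onto $\rho\rtimes Y$.

If $m=1$, a prime element of $\mathbb D^\times$ minus a suitable scalar is an operator $\zeta$ which maps the whole Jacquet module into the submodule in (K2). Let $\rho_2$ be a non-split extension of $\rho$ by itself. It is a quotient of $C_c^\infty(\mathbb D^\times)$, and $\zeta\rho_2\ne0$. We obtain a map from the Weil representation to $\rho_2\rtimes Y$ whose image contains $\rho\rtimes Y$.

(c) Let $\sigma$ belong to the space $V^0$, and let $V=V^0\oplus H^l$. Apply (D) to $\mathbb V=V\oplus(-V^0)$. The spaces $V'$ which appear have level $l$ with respect to $V$.

The maximal isotropic subspaces which meet $V^0$ trivially form an open orbit of $G(V)\times G(V^0)$. It contributes $(\chi\circ\det_l)\rtimes C_c^\infty(G(V^0))$ to the degenerate principal series, with genuine functions in the metaplectic case. The other orbits contribute no cuspidal constituent for the second group. Hence $Z[s,-s]\rtimes\sigma$ is a $G$-quotient of that series. It is unitary, so each of its constituents is a $G$-quotient of some $\omega_{V,V'}\otimes\omega_{-V^0,V'}$, and thus of $\omega_{V,V'}$.

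(d) Let $\Sigma$ be irreducible, with no letter $\chi_{\pm s}$. By the geometric lemma, $\chi_s\otimes\Sigma$ is the only constituent of $J(\chi_s\rtimes\Sigma)$ on which $A$ acts by $\chi_s$, and it occurs once. This gives the uniqueness.

By (K1) and Frobenius reciprocity, a Weil representation of level $l$ maps to $\chi_s\rtimes Y$, and the Jacquet module of the image maps onto $\chi_s\otimes Y$. So some $\tilde\Pi\in\mathcal Z_l$ has $\chi_s\otimes\Pi$ in its Jacquet module. Then $\tilde\Pi\hookrightarrow\chi_s\rtimes\Sigma$ for an irreducible $\Sigma$. By the uniqueness of the cuspidal support, $\Sigma$ has no letter $\chi_{\pm s}$. Therefore $\Sigma=\Pi$. ∎

### 3.3. A criterion.

**Theorem 6.** *If $l\ge1$, then every forced representation lies in $\mathcal Z_l$.*

*Proof.* Call the characters $\chi_z$ with $z\in s+\mathbb Z$ the *line*. Starting with a forced representation $\Pi^0$, choose embeddings $\Pi^{i-1}\hookrightarrow\rho_i\rtimes\Pi^i$, with $\Pi^i$ irreducible, until a cuspidal $\sigma$ is reached. If some word of $\Pi^{i-1}$ begins with a letter off the line, let $\rho_i$ be such a letter. Otherwise let $\rho_i=\chi_z$ be the first letter with the largest $z$.

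Letters off the line commute with those on it, so they are all removed first. If $\chi_z$ is followed by $\chi_{z'}$, then $z'\le z+1$, because otherwise the two could be exchanged.

The result is a word of $\Pi^0$, so its smallest exponent $a$ on the line satisfies $a\le s$. Consider the tail which begins at the last occurrence of $\chi_a$, and let $\Pi_a$ be the representation reached just before this letter is removed. By Lemma 5(a,b), it suffices to show that $\Pi_a\in\mathcal Z_{1-2a}$.

We have $\Pi_a\hookrightarrow\pi\rtimes\sigma$ for a constituent $\pi$ of the product of the letters of the tail. By our choice of first letters, every word of $\pi$ begins with $\chi_a$. By [Zel80], $\pi$ embeds in a product of characters $Z[a_i,b_i]$ with $a_1\ge a_2\ge\cdots$. Hence $a_1=a$. Since $a$ is the smallest exponent and occurs once, $\pi=Z[a,b]$ for some $b$.

Therefore the tail is $(\chi_a,\chi_{a+1},\dots,\chi_b)$. We rename the corresponding representations so that
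$$
\Pi_j\hookrightarrow\chi_j\rtimes\Pi_{j+1}\quad(a\le j\le b),\qquad \Pi_{b+1}=\sigma .
$$
The same argument gives $\Pi_j\hookrightarrow Z[j,b]\rtimes\sigma$ for each $j$.

We first find one $j$ with $\Pi_j\in\mathcal Z_{1-2j}$.

- If $b<0$, take $j=b+1$. No word of $\Pi_b$ begins with $\chi_{-b}$, so $\chi_b\rtimes\sigma$ is reducible. By (R), $\sigma\in\mathcal Z_{-1-2b}$.
- If $b\ge0$, take $j=\max(a,-b)$. Then $\Pi_j$ is a constituent of $Z[1-j,b]\times Z[j,-j]\rtimes\sigma$, where the first factor is absent if $j=-b$. Lemma 5(b,c) applies.

In both cases, for $a\le i<j$ we have $i<0$, and all the exponents of $\Pi_{i+1}$ have absolute value less than $|i|$. Lemma 5(d) now gives $\Pi_i\in\mathcal Z_{1-2i}$ for $i=j-1,\dots,a$ in turn. ∎

## 4. Eigenvectors in the Whittaker coinvariants.

### 4.1. Graded data.

Fix $c\ge2$, and let $l=c+\epsilon$ and $s=(1-l)/2$. We need gradings more general than those given by $\mathfrak{sl}_2$-triples. For $d\ge0$, a *graded datum of depth $d$* on $V$ consists of:

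- a decomposition $V=V^\flat\oplus H$, with $H=\ell\oplus\ell^*$;
- a $\mathbb Z$-grading of $V^\flat$ with $V_i^\flat\perp V_j^\flat$ unless $i+j=0$;
- an element $y\in\mathfrak g(V^\flat)$ of degree $-2$, whose kernel in $V^\flat$ has dimension $c-2$ and lies in $V^\flat_{\le-d}$.

We place $H$ in degree $0$. Since $y$ is injective on $V^\flat_{\ge1}$, by duality it maps $V^\flat_{\le1}$ onto $V^\flat_{\le-1}$. Hence
$$
c-2=\dim V^\flat_0+k,\qquad\text{where }k=\dim V^\flat_1. \tag{1}
$$
A nilpotent $y$ with $H\subseteq\ker y$ and $\dim\ker y=c$ gives a datum of depth $0$, by the choice of an $\mathfrak{sl}_2$-triple in $\mathfrak g(V^\flat)$. We call such a datum *neutral*.

Let $u\wedge v\in\mathfrak g$ denote the anti-symmetrization of the map $z\mapsto u(v,z)$. Then $B(y,u\wedge v)$ is a fixed non-zero multiple of $\operatorname{tr}_{\mathbb D/\mathbb F}(yu,v)$. Define $U$, $N$ and $\psi_y$ as in section 2.3, and let $N^\flat=N\cap G^\flat$. Put
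$$
R=N\exp(\ell\wedge V_1^\flat),\qquad \mathcal W(Y)=Y_{R,\psi_y},\qquad \lambda=\chi_{k/2}.
$$
The torus $A$ acts on $\mathcal W(Y)$. Let $\mathcal W(Y)^\lambda$ be its $\lambda$-eigenspace. The functor $\mathcal W$ is exact, so the property $\mathcal W(Y)^\lambda=0$ passes to submodules and to extensions.

The next lemma combines the exchange of roots, [GRS11], [GGS17], with Mautner's argument.

**Lemma 7.** *Iterated integration over $\exp(\ell^*\wedge V^\flat_{\ge2})$ defines a natural surjection*
$$
\Phi:\mathcal W(Y)\to (JY)_{N^\flat,\psi_y}.
$$
*It is $A$-equivariant after the twist which takes $\lambda$ to $\chi_s$. Its kernel contains no eigenvector of $A$.*

*Proof.* For $t\ge1$, regrade $V$ by placing $\ell$ in degree $t$ and $\ell^*$ in degree $-t$. Let $N_t$ be the group of degree $\ge2$ for this grading, and set
$$
E_t^+=\ell\wedge V^\flat_{1-t},\qquad E_t^-=\ell^*\wedge V^\flat_{1+t},\qquad R_t=N_t\exp E_t^- .
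$$
Then $R_1=R\exp(\ell\wedge\ell)$ and $R_{t+1}=N_t\exp E_t^+$. For large $t$, the group $R_t$ is the product of $N^\flat$ and the unipotent radical of $P$.

The spaces $E_t^\pm$ are isotropic for the form $B(y,[\cdot,\cdot])$. Their pairing has no kernel in $E_t^-$, and its kernel in $E_t^+$ is $E_t^0=\ell\wedge(\ker y\cap V^\flat_{1-t})$. By the Stone–von Neumann theorem, integration over $E_t^-$ is an isomorphism
$$
(Y_{R_t,\psi_y})_{E^0_t}\to Y_{R_{t+1},\psi_y}.
$$
It multiplies the eigenvalues of $a\in A$ by $|a|^{\dim V^\flat_{1+t}}$.

Let $\Phi$ be the composition of these isomorphisms with the projections onto the coinvariants of $\ell\wedge\ell$ and of the $E^0_t$. The modulus of $P$ is $\delta_P(a)=|a|^{\dim V^\flat+1+\epsilon}$, and (1) gives
$$
\frac k2+\dim V^\flat_{\ge2}-\frac{\dim V^\flat+1+\epsilon}{2}=s. \tag{2}
$$
This identifies the twist.

At each stage, an eigenvector of $A$ is fixed by an open subgroup of $\ell\wedge\ell$, or of $E_t^0$. It is then fixed by all the $A$-conjugates of that subgroup, hence by the whole group. This group is a union of compact subgroups, so the vector survives in the coinvariants. ∎

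### 4.2. Long Jordan blocks.

For $u\in\mathbb C$ define $TY=|\det_{c-2}|^u\rtimes Y$. We always take $u$ generic with respect to $\chi_s$ and the finitely many letters under consideration. Then $|\det_{c-2}|^u$ commutes with all of them under $\times$, and contributes no letter equal to $\chi_s$.

**Lemma 8.** *Let $n$ be the Witt index of $V$, and let $Y$ be a representation of $G$ of finite length with no forced irreducible submodule. Then $\mathcal W(T^mY)^\lambda=0$ for every $m\geq0$ and every graded datum of depth $2n$ on the space underlying $T^mY$.*

*Proof.* For a word $\mathbf w$ of $Y$, let $Y_{\mathbf w}$ be the direct summand of the Jacquet module all of whose constituents are $\mathbf w$. Consider the natural map $Y\to\bigoplus\operatorname{Ind}Y_{\mathbf w}$, where the sum is over the words without the letter $\chi_s$. An irreducible submodule of its kernel would be forced, so the map is injective. Since $\operatorname{Ind}Y_{\mathbf w}$ is filtered by copies of $I(\mathbf w)$, we may assume $Y=I(\mathbf w)$.

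Move the letters of $\mathbf w$ which are characters of $\mathbb D^\times$ to the left, keeping their order. This gives
$$
T^mY\cong\mu_1\times\dots\times\mu_j\rtimes Y_0,\qquad j\le n,\quad \mu_i\ne\chi_s,
$$
where $\chi_s$ is not an eigenvalue of $A$ on $JY_0$. By Lemma 7, $\mathcal W(Y_0)^\lambda=0$ for every graded datum. Now apply Lemma A.2(b) $j$ times. Each application increases the required depth by $2$. ∎

**Theorem 9.** *Let $\Pi$ be irreducible. If $\mathcal W(\Pi)^\lambda\ne0$ for a neutral datum, then $\Pi$ is forced. In particular $\Pi\in\mathcal Z_l$.*

*Proof.* Let $n$ be the Witt index of $V$. Lemma A.1, applied $n$ times, gives a datum of depth $2n$ with $\mathcal W(T^n\Pi)^\lambda\ne0$. Apply Lemma 8 and Theorem 6. ∎

## 5. The representation $\eta(\Pi')$.

Fix a dual pair $(V,V')$. We call a representation $Y$ of $G$ *small* if $\operatorname{Wh}_y(Y)=0$ for all nilpotent $y\in\tau(W^\circ)$. Small representations are closed under subquotients and extensions.

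By Theorems 2 and 3(a), the wave front set of a constituent of $\Omega(\Pi')$ consists of elements of rank at most $r$. By Lemma 1(i), such a constituent is small exactly when its wave front set misses $\tau(W^\circ)$.

### 5.1. Removing a hyperbolic plane.

Let $V=V^\flat\oplus H$, with $\dim V^\flat\ge r$. Smallness for $G^\flat$ refers to the pair $(V^\flat,V')$. A nilpotent $y\in\mathfrak g(V^\flat)\cap\tau(W^\circ)$ defines a neutral datum on $V$, with $c=\dim V-r$.

**Lemma 10.** *For such a datum, the cover of $G(H)$ acts on $\operatorname{Wh}_y(\omega)$ by a character, and $A$ acts on $\mathcal W(\omega)$ by $\lambda$.*

*Proof.* The first statement is contained in Theorem 3(b). The cover of $A$ acts on $(\mathcal S_y)_{R,\psi_y}$ by a character, so $A$ acts on $\mathcal W(\omega)$ by a character. By Lemma 7 and (K1), $\mathcal W(\omega)$ maps onto $\chi_s\otimes(\omega_{V^\flat,V'})_{N^\flat,\psi_y}$. This space is non-zero by Theorem 3(b), so the character is $\lambda$. ∎

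**Proposition 11.** *Let $X$ be a finite length subquotient of a direct sum of copies of $\omega|_G$. Let $Y$ be a finite length representation of $G^\flat$ with no non-zero small submodule. For any embedding $X\hookrightarrow\chi_s\rtimes Y$, the kernel $K$ of the corresponding map $JX\to Y$ is small.*

*Proof.* We may replace $Y$ by the image of $JX$. By Theorem 6 and Lemma 4, a forced representation of $G^\flat$ is, up to a twist, a constituent of a Howe quotient from a space of dimension $r-2$. By Theorem 3(a) it is small. Hence $Y$ has no forced irreducible submodule.

Fix $y$ as above. Let $m$ exceed the Witt index of $V$, and apply Lemma A.1 $m$ times to obtain a neutral datum $\tilde y$ of depth $2m$. Enlarge both $V$ and $V'$ by $H^{m(c-2)}$. By (K2), $T^mX$ is a subquotient of a sum of copies of the Weil representation of the enlarged pair. By Lemma A.1, $\tilde y$ lies in $\tau(W^\circ)$ for that pair. So, by Lemma 10, the cover of $G(H)$ acts on $\operatorname{Wh}_{\tilde y}(T^mX)$ by scalars, and $A$ acts on $\mathcal W(T^mX)$ by $\lambda$.

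We have an embedding
$$
T^mX\hookrightarrow T^m(\chi_s\rtimes Y)\cong\chi_s\rtimes T^mY .
$$
By Lemmas 8 and A.2(a), an element of $\mathcal W(T^mX)$ is determined by its germs at the isotropic lines $\ell'\subseteq H$.

The germ at $\ell'$ is already defined on the $(N,\psi_{\tilde y})$-coinvariants, where it is $U$-equivariant. Its kernel there has the form $K_{\ell'}\otimes\mathcal S_{\tilde y}$, with $K_{\ell'}\subseteq\operatorname{Wh}_{\tilde y}(T^mX)$. These subspaces satisfy $gK_{\ell'}=K_{g\ell'}$ for $g\in G(H)$. Since $G(H)$ permutes the lines transitively and acts by scalars, all the $K_{\ell'}$ coincide. Their intersection is zero, so the germ at $\ell$ alone is injective.

By Lemma A.2(c), this germ is $\Phi$ followed by the map induced by $J(T^mX)\to T^mY$. Let $K'$ be the kernel of the latter map. Since $\Phi$ is onto, $\operatorname{Wh}_{\tilde y}(K')=0$.

By the geometric lemma, $T^m(JX)$ is a subquotient of $J(T^mX)$. Thus, in the Grothendieck group,
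$$
[K']\ \ge\ [T^m(JX)]-[T^mY]\ =\ [T^mK].
$$
Hence $\operatorname{Wh}_{\tilde y}(T^mK)=0$, and Lemma A.1 gives $\operatorname{Wh}_y(K)=0$. ∎

### 5.2. The definition of $\eta(\Pi')$.

**Theorem 12.** *Let $(V,V')$ be any dual pair as in section 2.1. Let $\Pi'$ be an irreducible representation of $G'$ whose wave front set meets $\tau'(W^\circ)$.*

(i) *Exactly one constituent $\eta(\Pi')$ of $\Omega(\Pi')$ is not small, and it occurs once.*

(ii) *The map $\Pi'\mapsto\eta(\Pi')$ is injective.*

(iii) *All the leading orbits of $\eta(\Pi')$ lie in $\tau(W)$. Those of rank $r$ are exactly the lifts $\mathcal O$ of the leading orbits $\mathcal O'\subseteq\tau'(W^\circ)$ of $\Pi'$, and $c_{\mathcal O}(\eta(\Pi'))=c_{\mathcal O'}(\Pi')$.*

*Proof.* The open set $\tau'(W^\circ)$ contains a leading orbit of $\Pi'$, so $\Omega(\Pi')$ is not small, by Theorem 3(b). Given (i), the same theorem shows that $\operatorname{Wh}_y(\eta(\Pi'))\cong\operatorname{Wh}_{y'}(\Pi')$ for all nilpotent $y\in\tau(W^\circ)$. Then (iii) follows from Lemma 1(i) and Theorems 2 and 3(a).

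It remains to prove the following statement for all irreducible $\Pi'$.

$(*)$ *At most one constituent of $\Omega(\Pi')$, counted with multiplicity, is not small, and such a constituent determines $\Pi'$.*

*Step 1. The Witt index of $V$ is at least $2r$.* Here we use the method of Howe and Li.

Let $L\subseteq V$ be isotropic of dimension $r$, and let $Z=\exp(L\wedge L)$. The characters $\beta$ of $Z$ are forms on $L$. In the mixed model
$$
\omega=C_c^\infty(\operatorname{Hom}(L,V'))\otimes\omega_{L^\perp/L,V'},
$$
the group $Z$ acts at a point $\varphi$ through the pullback of the form of $V'$ by $\varphi$, [MVW87, Chapter 2]. So the non-degenerate $\beta$ with $\omega_{Z,\beta}\ne0$ form one $\operatorname{GL}(L)$-orbit. For such a $\beta$ we have, up to a fixed character,
$$
\Omega(\Pi')_{Z,\beta}\cong\Pi'\otimes\omega_{L^\perp/L,V'} .
$$
The isometry group of $\beta$ acts through its isomorphism with $G(V')$. The unipotent radical of the stabilizer of $L$ acts irreducibly on the second factor. Thus this module is irreducible and determines $\Pi'$. Hence exactly one constituent of $\Omega(\Pi')$ has coinvariants for a non-degenerate $\beta$, and it determines $\Pi'$.

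We check that every non-small constituent $X$ has such coinvariants. Let $y$ have rank $r$ and lie in a leading orbit $\mathcal O$ of $X$. By Lemma 1(iii), $M_1$ contains $H^r$. Take a complement to $\ker y$ which is orthogonal to $M_1$, and a map from it to $M_1$ which reverses the sign of the form. Its graph is an isotropic complement to $\ker y$, which we take for $L$. Then $y$ defines a non-degenerate form on $L$.

Choose a lattice $\Lambda\subseteq\mathfrak g$ with annihilator $\Lambda^\perp$ so small that all the elements of $y+\Lambda^\perp$ are non-degenerate on $L$. We also require that this set meet no other orbit with a non-zero coefficient for $X$. For large $n$, the function $\psi_{\varpi^{-2n}y}$ is a character of the group $\exp(\varpi^{2n}\Lambda)$. Its multiplicity in $X$ is
$$
c_{\mathcal O}(X)\,\mu_{\mathcal O}\big(\varpi^{-2n}(y+\Lambda^\perp)\big)\neq0 .
$$
An eigenvector for this character survives in $X_{Z,\beta}$ for some $\beta$. This $\beta$ is the restriction of an element of $\varpi^{-2n}(y+\Lambda^\perp)$, so it is non-degenerate. This proves $(*)$.

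*Step 2. If $(*)$ holds for $V=V^\flat\oplus H$, then it holds for $V^\flat$.* We may assume $\dim V^\flat\ge r$.

By (K1), $J\Omega(\Pi')$ maps onto the Howe quotient $\Omega^\flat(\Pi')$ for $V^\flat$. The constituents of the kernel occur in Howe quotients from a space of dimension $r-2$, so the kernel is small. By Lemma 7, $J$ takes small representations to small ones. Thus the non-small constituents of $\Omega^\flat(\Pi')$, if there are any, are those of $JX$, where $X$ is the non-small constituent of $\Omega(\Pi')$. By Lemmas 7 and 10, $A$ acts by $\chi_s$ on $JX$ modulo its largest small submodule.

Suppose that $JX$ has two non-small constituents. Choose a $G^\flat$-submodule $K$ which is maximal subject to neither $K$ nor $Y=JX/K$ being small. Then $Y$ has no non-zero small submodule. Hence $A$ acts on $Y$ by $\chi_s$, and $X$ embeds in $\chi_s\rtimes Y$. This contradicts Proposition 11.

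Suppose next that inequivalent $\Pi_1',\Pi_2'$ give the same non-small constituent $\Sigma$ for $V^\flat$. The corresponding $X_1,X_2$ are inequivalent by $(*)$ for $V$. The quotient $Y_i$ of $JX_i$ by its largest small submodule contains $\Sigma$, and $Y_i/\Sigma$ is small. Glue $Y_1$ and $Y_2$ along $\Sigma$, and let $Y$ be the quotient of the result by its largest small submodule.

Both maps $JX_i\to Y$ are non-zero, so $X_1\oplus X_2$ embeds in $\chi_s\rtimes Y$. But $\Sigma$ occurs twice in $J(X_1\oplus X_2)$ and once in $Y$. This again contradicts Proposition 11.

Descending induction along the Witt tower completes the proof. ∎

## 6. The converse theorem and its consequences.

### 6.1. The theorem.

Let $y$ be a nilpotent element of rank $r$ which satisfies (H), and let $\mathcal O$ be its orbit. Choose $H\subseteq M_1$ and form the neutral datum. The number $k$ of Jordan blocks of even size is congruent to $r$ modulo $2$.

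In the next lemma, if $V$ is symplectic, $G$ may be either the symplectic or the metaplectic group. The parity argument is that of [Mœ96] and [JLS16].

**Lemma 13.** *Let $\Pi\in\operatorname{Irr}_{\mathcal O}(G)$. Then $A$ has an eigenvector in $\mathcal W(\Pi)$. Write its eigenvalue as $\mu|\cdot|^{k/2}$.*

(i) *If $\mathbb D=\mathbb F$, then $\mu^2=1$. If $V$ is symplectic, then $G$ is metaplectic exactly when $r$ is odd.*

(ii) *If $\mathbb D\ne\mathbb F$, then $\mu|_{\mathbb F^\times}$ is the $r$-th power of the norm residue character.*

*Proof.* We have $\mathcal W(\Pi)=\operatorname{Wh}_y(\Pi)\otimes(\mathcal S_y)_{R,\psi_y}$. The first factor is non-zero and finite-dimensional by Theorem 2, and the cover of $A$ acts on the second by a character. This gives the eigenvector.

The kernel of the action on $\operatorname{Wh}_y(\Pi)$ is open and normal, so it contains the unipotent elements of $G(M_1)$. They therefore act on $\Pi_{N,\psi_y}$ through the Weil representation attached to $M_1\otimes V_1^\flat$.

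If $V$ is not quadratic, restrict to $\operatorname{SL}_2(\mathbb F)\subseteq G(H)$, which is generated by unipotent elements. We get a multiple of the Weil representation of the quadratic space over $\mathbb F$ underlying $V^\flat_1$. It is genuine exactly when that space has odd dimension. In the Schrödinger model the diagonal torus acts on the value at $0$ by $|\cdot|^{k/2}$ times the discriminant character. This proves the assertions in these cases.

If $V$ is quadratic, then $\dim M_1\ge3$, so every square $a^2\in A$ is a product of unipotent elements of $G(M_1)$. In the Weil representation of the orthogonal group, $a^2$ acts on the coinvariants by $|a^2|^{k/2}$. Hence $\mu^2=1$. ∎

**Theorem 14.** *Let $\mathcal O\subseteq\mathfrak g(V)$ be a nilpotent orbit which satisfies* (H). *Let $V'$ be the space with $\mathcal O\subseteq\tau(W^\circ)$, let $(G,G')$ be the corresponding dual pair, and let $\mathcal O'$ be the descent of $\mathcal O$. Then*
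$$
(\nu,\Pi')\mapsto\nu\otimes\eta(\Pi')
$$
*is a bijection from $\{\text{characters of }G(V)\}\times\operatorname{Irr}_{\mathcal O'}(G')$ onto $\operatorname{Irr}_{\mathcal O}(G)$, and*
$$
c_{\mathcal O}(\nu\otimes\eta(\Pi'))=c_{\mathcal O'}(\Pi').
$$
*If $V$ is symplectic, the other one of the symplectic and metaplectic groups has no irreducible representation with the leading orbit $\mathcal O$.*

*Proof.* By Theorem 12 the map is well defined and preserves the coefficients. The last statement is Lemma 13(i).

Let $\Pi\in\operatorname{Irr}_{\mathcal O}(G)$, and let $\mu$ be as in Lemma 13. If $V$ is quadratic, a twist by a character of the spinor norm makes $\mu=1=\chi$. If $\mathbb D\ne\mathbb F$, a twist by a character of the determinant makes $\mu=\chi$. If $V$ is symplectic, we use the quadratic character $\mu$ as the character $\chi$ of sections 3 and 4.

Then $\mathcal W(\Pi)^\lambda\ne0$. By Theorem 9 and Lemma 4, a twist of $\Pi$ is a constituent of $\Omega(\Pi')$ for a pair $(V,V'')$ with $\dim V''=r$. Since $\operatorname{Wh}_y(\Pi)\neq0$, Theorem 3(a) gives $y=\tau(w)$ with $w\in\operatorname{Hom}(V'',V)$. As $y$ has rank $r$, the map $w$ is injective and $V''\cong V'$. Our constituent is not small, so it is $\eta(\Pi')$. By Theorem 12(iii), $\Pi'\in\operatorname{Irr}_{\mathcal O'}(G')$. This proves surjectivity.

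By Theorem 3(b), the cover of $G(H)$ acts on $\operatorname{Wh}_y(\eta(\Pi'))$ by a character which does not depend on $\Pi'$. So $\nu\otimes\eta(\Pi')$ determines $\nu|_{G(H)}$. The characters of $G(V)$ factor through the determinant and, in the orthogonal case, the spinor norm. They are therefore determined by their restrictions to $G(H)$. Hence $\nu$ is determined, and then so is $\Pi'$, by Theorem 12(ii). ∎

### 6.2. The rank of a representation.

The leading orbits of a representation need not lie in one geometric orbit, [Tsa24]. Nevertheless, one leading orbit with the property (H) bounds the rank of all the others.

**Corollary 15.** *Let $\Pi$ be an irreducible representation of a symplectic, metaplectic, orthogonal or unitary group.*

(i) *If a leading orbit of $\Pi$ has rank $r$ and satisfies* (H), *then every element of $\operatorname{WF}(\Pi)$ has rank at most $r$.*

(ii) *Let $r$ be the largest rank in $\operatorname{WF}(\Pi)$. Assume that $r$ is less than the Witt index of $V$, and that $\dim V\ge2r+3$ if $V$ is quadratic. Then $\Pi=\nu\otimes\eta(\Pi')$ for a pair with $\dim V'=r$, and*
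$$
\operatorname{WF}(\Pi)=\overline{\tau\big(\tau'^{-1}(\operatorname{WF}(\Pi'))\big)}.
$$

*Proof.* Part (i) follows from Theorems 14 and 12(iii).

In (ii), a leading orbit of rank $r$ satisfies (H), by Lemma 1(iii) and the inequality $\dim M_1\ge\dim V-2r$. So Theorem 14 applies. Theorem 3(a) gives the inclusion $\subseteq$. By Theorem 12(iii) and Lemma 1(i), $\operatorname{WF}(\Pi)$ contains $\tau(w)$ whenever $w\in W^\circ$ and $\tau'(w)\in\operatorname{WF}(\Pi')$. Lemma 1(ii) gives the opposite inclusion. ∎

Part (ii) is the analogue of Li's classification for representations which need not be unitary.

### 6.3. Iterated descent.

Let $p$ be the size of the largest Jordan block of $y$, and let $V^{(j)}=V/\ker y^j$ be the successive descents. Let $G^{(0)}=G$, and let $G^{(j)}$ be the second member of the dual pair $(V^{(j-1)},V^{(j)})$. Put $n_j=\dim V^{(j)}$. Let $n_{-1}=1$ if $G$ is metaplectic, and $n_{-1}=0$ otherwise.

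**Corollary 16.** *Suppose that each of $M_1,\dots,M_{p-1}$ is isotropic and is not a two-dimensional quadratic space.*

(i) *If $n_{j-1}\not\equiv n_{j+1}\pmod 2$ for some symplectic $V^{(j)}$ with $0\le j\le p-2$, then $\operatorname{Irr}_{\mathcal O}(G)$ is empty.*

(ii) *Otherwise iterated lifting identifies $\operatorname{Irr}_{\mathcal O}(G)$ with the set of sequences $(\nu_0,\dots,\nu_{p-2},\sigma)$, where $\nu_j$ is a character of $G(V^{(j)})$ and $\sigma$ is a finite-dimensional irreducible representation of $G^{(p-1)}$. The coefficient $c_{\mathcal O}$ equals $\dim\sigma$.*

*Proof.* The non-degenerate part of the kernel of the $j$-th descent of $y$ is $M_{j+1}$, up to scaling. Apply Theorem 14 $p-1$ times. The last orbit is $\{0\}$, which is leading exactly for the finite-dimensional representations. ∎

### 6.4. Examples.

**Remark 1.** Let $n\ge2$, and let $\mathcal O\subseteq\mathfrak{sp}_{2n}$ have the partition $(2n-2,1,1)$. Its descent is the regular orbit of a split $\mathrm O_{2n-3}$. Hence the genuine irreducible representations of the metaplectic group with the leading orbit $\mathcal O$ correspond bijectively to the generic irreducible representations of this orthogonal group. They all have $c_{\mathcal O}=1$. For large $n$ this pair is far outside the stable range.

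**Remark 2.** Neither half of (H) can be omitted. If $V$ is anisotropic and $y=0$, the conclusion of Theorem 14 would say that all the irreducible representations of $G$ are characters.

For the split group $\mathrm O_5$, the representation $(\mu\circ\det_2)\rtimes1$ has the leading orbit $(3,1,1)$ with $M_1=H$. For generic $\mu$, its cuspidal support shows that it is not a twist of a constituent of a Howe quotient from a symplectic plane.

**Remark 3.** One cannot replace $\eta(\Pi')$ by the irreducible quotient of $\Omega(\Pi')$. For the pair $(\operatorname{Sp}_{2n},\mathrm O(H))$ with $n\ge3$, let $\Pi'$ be induced from $|\cdot|^n$. That quotient is then trivial, while $\eta(\Pi')$ has the leading orbit $(2,2,1^{2n-4})$.

## Appendix A. The coinvariants of an induced representation

Fix a graded datum of depth $d\ge2$ on $V$, and let $Y=(\mu\circ\det_m)\rtimes Y_0$. Then $Y$ is the space of sections of an equivariant sheaf on the variety of $m$-dimensional isotropic subspaces $L\subseteq V$.

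Each $U$-orbit on this variety contains exactly one graded subspace. By [BZ76], the orbits of the parabolic subgroup with the Lie algebra $\mathfrak g_{\ge0}$ give finite filtrations of $Y_{N,\psi_y}$ and of $\mathcal W(Y)$. The successive quotients are spaces of sections of sheaves on the varieties of graded subspaces. The stalk at $L$ is the space of coinvariants of the compactly supported sections over $UL$. We compute three kinds of stalks.

**(S1)** *The stalk at $L$ is zero unless $yL=0$.*

Indeed, the group $\exp(L\wedge V)_{\geq2}$ fixes $L$ and acts trivially on the fiber at $L$. The character $\psi_y$ is trivial on this group only if $yL=0$. The same applies along $UL$, because $U$ fixes $\psi_y|_N$.

**(S2)** *Let $L\subseteq\ker y\cap V^\flat$. Then $y$ induces a graded datum of depth $d-2$ on $L^\perp/L$, with the same $c$ and $k$. The stalk of $\mathcal W(Y)$ at $L$ is, as an $A$-module, a direct sum of one or more copies of $\mathcal W(Y_0)$.*

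The space $L$ lies in degrees $\le-d$, so $y^{-1}(L)\cap V^\flat$ lies in degrees $\le2-d$. The components of degrees $0$ and $1$ do not change, so (1) gives the first assertion.

Let $Q$ be the stabilizer of $L$, with the Lie algebra $\mathfrak q$. Then $\mathfrak q$ contains $H\wedge V_1^\flat$. So the $R$-orbits in $UL$ are the translates of $RL$ by $\exp\mathfrak c$, where $\mathfrak c\subseteq\mathfrak g(V^\flat)_1$ is a complement to $\mathfrak q_1$ in $\mathfrak g_1$. These translations commute with $A$ and preserve $\psi_y|_R$.

The group $R\cap Q$ maps onto the group $R$ of the induced datum, compatibly with the characters. Hence the orbit $RL$ contributes $\mathcal W(Y_0)$, twisted by the modulus of $A$ on $R/(R\cap Q)$. This modulus is $1$, because $\ell\wedge V^\flat$ and $\ell^*\wedge V^\flat$ each contribute $m$ dimensions. So the stalk is $C_c^\infty(\mathfrak c)\otimes\mathcal W(Y_0)$.

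**(S3)** *Let $m=1$. The torus $A$ acts on the stalks of $\mathcal W(Y)$ at $\ell$ and at $\ell^*$ by characters. Each of them equals $\lambda$ only if $\mu=\chi_s$.*

In $U\ell$ only the orbit $R\ell=\exp(\ell^*\wedge V^\flat_{\ge2})\ell$ contributes. Indeed, $\exp(\ell\wedge V_1^\flat)$ acts trivially on the fiber at $\ell$, and every non-zero element of $\ell^*\wedge V_1^\flat$ moves $\psi_y$ to a character which is non-trivial on this group. Integration over $R\ell$ identifies the stalk with $(Y_0)_{N^\flat,\psi_y}$.

For the other line, $U\ell^*=R\ell^*=\exp(\ell\wedge V^\flat_{\ge1})\ell^*$. The two characters are therefore
$$
\mu(a)\,\delta_P(a)^{1/2}\,|a|^{-\dim V^\flat_{\ge2}}\qquad\text{and}\qquad \mu(\bar a)^{-1}\,\delta_P(a)^{-1/2}\,|a|^{k+\dim V^\flat_{\ge2}} .
$$
The claim follows from (2) and the identity $\chi(\bar a)^{-1}=\chi(a)$.

**Lemma A.1.** *Start with a neutral datum $y$ of depth $d\ge0$ on $V$. Increase the size of every Jordan block in $V^\flat$ by $2$. This gives a neutral datum $\tilde y$ of depth $d+2$ on $\tilde V=V\oplus H^{c-2}$, with the same $c$ and $k$. It has the following properties.*

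(a) $\tilde V/\ker\tilde y\cong(V/\ker y)\oplus H^{c-2}$.

(b) *For every representation $Y$ of $G$ there is an $A$-equivariant embedding $\mathcal W(Y)\hookrightarrow\mathcal W(TY)$.*

(c) *For every representation $K$ of $G^\flat$, if $\operatorname{Wh}_y(K)\neq0$ then $\operatorname{Wh}_{\tilde y}(TK)\ne0$.*

*Proof.* Let $L=\ker\tilde y\cap\tilde V^\flat$. It is isotropic of dimension $c-2$. Scale the forms on the new blocks so that the datum induced on $L^\perp/L$ is the given one.

For the form $(\tilde yu,v)$ on $\tilde V/\ker\tilde y$, the subspace $\ker\tilde y^2/\ker\tilde y$ is isotropic of dimension $c-2$. Its orthogonal complement modulo itself is $V/\ker y$. This proves (a).

The isotropic subspaces of dimension $c-2$ which meet $\tilde V_{\ge0}$ trivially form an open set, stable under $AU$. The only graded subspace in this set killed by $\tilde y$ is $L$. By (S1) and (S2), the sections supported in this set give a submodule of $\mathcal W(TY)$ which contains $\mathcal W(Y)$. This proves (b). The same computation with $H$ omitted proves (c). ∎

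**Lemma A.2.** *Let the datum on $V$ have depth $d\ge2$, and let $Y=\mu\rtimes Y_0$, where $\mu$ is a character of $\mathbb D^\times$. Assume that $\mathcal W(Y_0)^\lambda=0$ for all graded data of depth $d-2$.*

(a) *An element of $\mathcal W(Y)^\lambda$ is determined by its germs at the isotropic lines of $H$.*

(b) *If $\mu\ne\chi_s$, then $\mathcal W(Y)^\lambda=0$.*

(c) *The germ at $\ell$ is the map $\Phi$ of Lemma 7, followed by the map induced by the evaluation $JY\to Y_0$.*

*Proof.* By (S1), only the lines in $\ker y\cap V^\flat$ and the lines in $H$ contribute. The former belong to the open set of the lines not contained in $V_{\ge0}$. Hence there is an exact sequence
$$
0\to\mathcal W_-\to\mathcal W(Y)\to\mathcal W_0\to0,
$$
where $\mathcal W_0$ is the space of sections of a sheaf on the set of isotropic lines of $H$.

The torus $A$ fixes every line in $V^\flat$. So a $\lambda$-eigenvector in $\mathcal W_-$ would give one in a stalk of type (S2), contrary to the assumption. This proves (a).

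The support of an eigenvector in $\mathcal W_0$ is closed, non-empty and $A$-stable. It therefore contains $\ell$ or $\ell^*$, and (S3) gives (b).

The boundary of $R\ell$ consists of lines in $V_{\ge1}$, which contribute nothing. So every class in $\mathcal W(Y)$ is represented by a section whose restriction to $R\ell$ has compact support. On such a section both maps in (c) are given by the integral over $\exp(\ell^*\wedge V^\flat_{\ge2})$. ∎
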